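\documentclass[12pt]{amsart}

\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\sk}{sk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{Z}_+}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Framed quiver moduli and $(q,t)$-characters]{Framed quiver moduli and $(q,t)$-characters -- the non-simply laced case}
\author{Claude}
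\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every simple Lie algebra, the Kazhdan-Lusztig type conjecture of Hernandez \cite{Her04} on the characters of simple finite-dimensional modules over quantum affine algebras. This extends Nakajima's theorem \cite{Nak04} from the simply-laced case. The proof identifies each $\ell$-weight space of a simple module with the multiplicity space of a skyscraper sheaf in the decomposition theorem for a moduli space of framed quiver representations. This identification holds for every symmetrizable Cartan matrix and every rational highest $\ell$-weight. As applications, we obtain character algorithms for shifted quantum affine algebras and for quantum toroidal algebras, and we show that the simple characters of all twisted quantum affine algebras are foldings of untwisted ones.
\end{abstract}

\maketitle

\section{Introduction}\label{Section 1}

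Let $\g$ be a simple Lie algebra. Kirillov and Reshetikhin \cite{KR87} predicted the characters of a distinguished family of simple modules over the Yangian of $\g$, now called KR-modules, in terms of the $Q$-system and of fermionic sums. Hatayama \emph{et al.} \cite{HKOTY99} formulated graded versions of these predictions for quantum affine algebras. The main steps of the proof were taken first for simply-laced $\g$, and the other types required separate work. The $Q$-system was established by Nakajima \cite{Nak03} in the simply-laced case and by Hernandez \cite{Her06} in general. After the ungraded fermionic formula was proved in \cite{DFK08}, the graded $M=N$ identity was obtained from the quantum $Q$-system by Di Francesco and Kedem \cite{DFK14} in the simply-laced case, and by Lin \cite{Lin19} in the remaining cases.

In the simply-laced case, Nakajima's result on KR-modules comes from a theorem on \emph{all} simple modules. The $q$-characters of Frenkel and Reshetikhin \cite{FR99} admit a $t$-deformation \cite{Nak04, VV03}, and the $q$-character of any simple module is computed from it by an algorithm of Kazhdan-Lusztig type \cite{Nak01, Nak04}. The proof uses graded quiver varieties, which are available only for simply-laced $\g$. Hernandez \cite{Her04} constructed the deformation and the algorithm algebraically for every $\g$, and conjectured that the algorithm always gives the simple characters.

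This conjecture has been approached by comparing non-simply laced algebras with simply-laced ones. Hernandez and Oya \cite{HO19} proved it for a subcategory in type $B$. Fujita, Hernandez, Oh and Oya proved it in type $B$ \cite{FHOO22}, and in all types for the modules that correspond to cluster monomials \cite{FHOO23}. They also established the expected positivity properties of the output of the algorithm. Fujita and Qin \cite{FQ26} settled type $C$. As far as we know, the conjecture has remained open in types $F_4$ and $G_2$.

In this paper we prove the conjecture in all types at once. We do not compare different types, and we do not use Nakajima's theorem. Instead, we give a geometric description of the simple modules that applies to any Cartan matrix.

\subsection{Main results}

Let $C=(C_{\alpha\beta})_{\alpha,\beta\in I}$ be a symmetrizable generalized Cartan matrix, with $B_{\alpha\beta}=d_\alpha C_{\alpha\beta}$ symmetric and the $d_\alpha$ positive integers. Let $q\in\C^*$ be not a root of unity. An $\ell$-weight is a tuple $\psi=(\psi_\alpha(z))_{\alpha\in I}$ of nonzero rational functions. It is the highest $\ell$-weight of a simple module $L(\psi)$ over the (possibly shifted) quantum loop algebra of $C$.

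Let $\Gamma$ be the quiver with vertex set $I\times\C^*$ and with one arrow
\begin{equation}\label{eq:quiver}
(\alpha,c)\longrightarrow(\beta,cq^{-B_{\alpha\beta}})\qquad\text{whenever }B_{\alpha\beta}\neq0.
\end{equation}
In finite type, this is the quiver used by Hernandez and Leclerc \cite{HL16} to interpret the $T$-system as cluster mutation. For a vertex $j=(\alpha,c)$, let $N_j=N_j(\psi)\in\Z$ be the order of the pole of $\psi_\alpha$ at $c$. Add a vertex $\infty$ to $\Gamma$, with $N_j$ arrows $\infty\to j$ if $N_j>0$, and $-N_j$ arrows $j\to\infty$ if $N_j<0$.

For a dimension vector $v$ of $\Gamma$, consider the representations of the enlarged quiver that have dimension $v$ on $\Gamma$ and dimension $1$ at $\infty$. We impose no relations. Let $X(v)$ be the smooth moduli space of those generated by the line at $\infty$, and let $M(v)$ be the affine moduli space of semisimple ones. Semisimplification is a projective morphism $\pi:X(v)\to M(v)$. Let $\C_0$ be the skyscraper sheaf at the class $0\in M(v)$ of the zero representation, and put
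\begin{equation}\label{eq:G}
G_N(v)=\sum_{n\in\Z}t^n\cdot\bigl(\text{multiplicity of }\C_0[n]\text{ as a summand of }\pi_*\C_{X(v)}[\dim X(v)]\bigr).
\end{equation}
Finally, write $A^{-v}=\prod_jA_j^{-v_j}$, where the $A_j$ are the simple $\ell$-roots (see Section \ref{Section 2}).

\begin{theorem}\label{1.1}
For every symmetrizable $C$ and every $\ell$-weight $\psi$, the $q$-character of $L(\psi)$ is
\begin{equation*}
\chi_q(L(\psi))=\sum_vG_{N(\psi)}(v)\big|_{t=1}\;\psi A^{-v}.
\end{equation*}
\end{theorem}

Now let $C$ be the Cartan matrix of $\g$. The simple finite-dimensional modules are the $L(m)$ with $m$ a dominant monomial. Hernandez attaches to $m$ a standard element $E_t(m)$ of a quantum torus, and a bar-invariant element $L_t(m)$ that is computed recursively from the standard ones. Our main theorem identifies $L_t(m)$.

\begin{theorem}\label{1.2}
Let $\g$ be any simple Lie algebra and let $m$ be a dominant monomial. Then
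\begin{equation*}
L_t(m)=\sum_vG_{N(m)}(v)\,mA^{-v},\qquad\text{and hence}\qquad L_t(m)\big|_{t=1}=\chi_q(L(m)).
\end{equation*}
Moreover, $E_t(m)=L_t(m)+\sum_{m'<m}P_{m,m'}(t)L_t(m')$ with $P_{m,m'}\in t\N[t]$, and $P_{m,m'}(1)$ is the multiplicity of $L(m')$ in the standard module of $m$.
\end{theorem}

The same algorithm then gives the character of $L(\psi)$ for every rational $\psi$ (Corollary \ref{5.2}). Theorem \ref{1.2} also extends to every symmetrizable $C$ with $C_{\alpha\beta}C_{\beta\alpha}\leq3$ for $\alpha\neq\beta$ (Theorem \ref{5.3}). This includes the quantum toroidal algebras of all untwisted types other than $A_1^{(1)}$.

Our last result concerns twisted quantum affine algebras. Let $\g$ be simply-laced, let $\sigma$ be a diagram automorphism of order $r\in\{2,3\}$, and let $\omega$ be a primitive $r$-th root of unity. The folding of an $\ell$-weight $\psi$ is defined by $\psi^\sigma_\alpha(z)=\prod_{k=0}^{r-1}\psi_{\sigma^k\alpha}(\omega^kz)$.

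\begin{theorem}\label{1.3}
Suppose that the zeros and poles of $\psi$ in $\C^*$ lie in $q^\Z$. Then the $q$-character of the simple module $L^\sigma(\psi^\sigma)$ over the twisted algebra is obtained from $\chi_q(L(\psi))$ by folding each $\ell$-weight. In particular, the two modules have the same dimension.
\end{theorem}

This was proved for KR-modules by Hernandez \cite{Her10}, and for finite-dimensional modules in the classical types by Fujita and Qin \cite{FQ26}.

Several ideas in the proofs come from earlier work. Realizing a simple module as the image of an intersection form is a standard method of geometric representation theory, used in \cite{Nak01}. Negu\c{t} \cite{Neg25} described the modules $L(\psi)$ by shuffle algebras and residues. The operators of Section \ref{Section 3} are a local version of this description, of the kind that appears for cohomological Hall algebras \cite{KS11} and quiver Yangians \cite{LY20}. The spaces $X(v)$ and their local structure were studied in \cite{ER09, MR19}. Truncation of $q$-characters is taken from \cite{HL16}, and Theorem \ref{4.3} is a triangularity property in the sense of Qin \cite{Qin17}. Other geometric approaches to non-simply laced modules, through quivers with potential and through Coulomb branches, are given in \cite{HL16, VV23, VV25}. The new point here is that no potential is needed: the skyscraper summands for the quiver without relations already give every simple module, with its $t$-grading.

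The paper is organized as follows. Section \ref{Section 2} recalls $q$- and $(q,t)$-characters, and gives a criterion for membership in the quantum Grothendieck ring. In Section \ref{Section 3} we attach a graded space to any quiver, and show that for $\Gamma$ it is $L(\psi)$. In Section \ref{Section 4} we interpret this space geometrically, prove Theorem \ref{1.1}, and determine the effect of adding one framing arrow. Theorems \ref{1.2} and \ref{1.3} are proved in Section \ref{Section 5}.

\section{Characters of quantum loop algebras}\label{Section 2}

\subsection{Preliminaries}

Put $q_\alpha=q^{d_\alpha}$ and
\begin{equation*}
S_{\alpha\beta}(z,y)=\frac{q^{-B_{\alpha\beta}}z-y}{z-q^{-B_{\alpha\beta}}y}.
\end{equation*}
The quantum loop algebra is generated by the coefficients of series $x_\alpha^\pm(z)=\sum_nx^\pm_{\alpha,n}z^{-n}$ and $\phi_\alpha^\pm(z)=\sum_n\phi^\pm_{\alpha,n}z^{-n}$, where $\phi^\pm_\alpha(z)$ is a Laurent series in $z^{\mp1}$. The $\phi^\pm_{\alpha,n}$ commute, and
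\begin{gather}
\phi^\pm_\alpha(z)x^-_\beta(y)=S_{\alpha\beta}(z,y)x^-_\beta(y)\phi^\pm_\alpha(z),\qquad
x^+_\beta(y)\phi^\pm_\alpha(z)=S_{\alpha\beta}(z,y)\phi^\pm_\alpha(z)x^+_\beta(y),\label{eq:R1}\\
[x^+_{\alpha,n},x^-_{\beta,n'}]=\delta_{\alpha\beta}\,\kappa_\alpha\,(\phi^+_{\alpha,n+n'}-\phi^-_{\alpha,n+n'}).\label{eq:R2}
\end{gather}
Here $\kappa_\alpha=(q_\alpha-q_\alpha^{-1})^{-1}$, and $S_{\alpha\beta}$ is expanded in the same direction as $\phi^\pm_\alpha$. There are further relations among the $x^+$'s and among the $x^-$'s, which we will not need.

The module $L(\psi)$ is generated by a vector that is killed by all $x^+_{\alpha,n}$, and on which $\phi^\pm_\alpha(z)$ act by the two expansions of $\psi_\alpha(z)$. It is graded by the number of factors $x^-$ of each color $\alpha$, and it is simple as a graded module. It is a module over the usual algebra when $\psi_\alpha(0)\psi_\alpha(\infty)=1$ for all $\alpha$, and over a shifted one in general \cite{CP95, Her05b, Her23}.

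The relations above determine the action of $x^+$ and $\phi^\pm$ on all words in the $x^-$'s applied to the generating vector. Hence $L(\psi)$ is the \emph{only} graded simple highest weight module of highest $\ell$-weight $\psi$ on which these relations hold.

The $q$-character $\chi_q(L(\psi))$ is the formal sum of the joint generalized eigenvalues of the $\phi^\pm_\alpha(z)$, counted with multiplicity \cite{FR99}. When $C$ is not of finite type, we count them separately in each degree. For $j=(\beta,c)$, we let $A_j^{-1}$ be the $\ell$-weight $(S_{\alpha\beta}(z,c))_{\alpha\in I}$.

\subsection{$(q,t)$-characters}\label{Section 2.2}

In the rest of this section, $C$ is of finite type. As usual, it suffices to consider spectral parameters in $q^\Z$, and we write $(\alpha,k)$ for the vertex $(\alpha,q^k)$. Let $Y_{\alpha,k}$ be the $\ell$-weight whose $\alpha$-th component is $(q_\alpha z-q^k)/(z-q_\alpha q^k)$ and whose other components are $1$. Then
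\begin{equation}\label{eq:A}
A_{\alpha,k}=Y_{\alpha,k-d_\alpha}Y_{\alpha,k+d_\alpha}\cdot\bigl(\text{a product of factors }Y_{\beta,l}^{-1}\text{ with }\beta\neq\alpha,\ |l-k|<d_\alpha\bigr).
\end{equation}
For a monomial $m=\prod Y_{\alpha,k}^{u_{\alpha,k}(m)}$ we have
\begin{equation}\label{eq:N}
N_{(\alpha,k)}(m)=u_{\alpha,k-d_\alpha}(m)-u_{\alpha,k+d_\alpha}(m).
\end{equation}
We call $m$ \emph{$\alpha$-dominant} if $u_{\alpha,k}(m)\geq0$ for all $k$, and \emph{dominant} if this holds for all $\alpha$. The module $L(m)$ is finite-dimensional when $m$ is dominant \cite{CP95}. By \eqref{eq:A}, the $A_j$ are multiplicatively independent. We write $m'\leq m$ if $m'=mA^{-v}$ for a dimension vector $v$.

\begin{lemma}\label{2.1}
Let $m$ involve only variables $Y_{\alpha,l}$ with $k_1\leq l\leq k_2$. If $mA^{-v}$ is dominant, then $v$ is supported on the vertices $(\alpha,l)$ with $k_1+d_\alpha\leq l\leq k_2-d_\alpha$, and there are only finitely many such $v$. The same holds if $v$ is supported in one color $\alpha$ and $mA^{-v}$ is $\alpha$-dominant.
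\end{lemma}

\begin{proof}
Choose $(\alpha,l)$ in the support of $v$ with $l+d_\alpha$ maximal. By \eqref{eq:A}, the variable $Y_{\alpha,l+d_\alpha}$ has a negative exponent in $A^{-v}$, so $l+d_\alpha\leq k_2$. The lower bound is symmetric. The condition $u_{\alpha,l-d_\alpha}(mA^{-v})\geq0$ bounds $v_{\alpha,l}$ in terms of $m$ and of the $v_{\beta,l'}$ with $l'-d_\beta<l-d_\alpha$. This gives the finiteness.
\end{proof}

Let $\mathcal{Y}_t$ be the free $\Z[t^{\pm1/2}]$-module on the monomials, with the product $m*m'=t^{\cN(m,m')/2}mm'$. Here $\cN$ is the skew-symmetric form that Hernandez defines from the inverse quantum Cartan matrix. We will only use its property
\begin{equation}\label{eq:compat}
\cN(m,A_j^{-1})=2N_j(m).
\end{equation}
Juxtaposition always denotes the commutative product. The bar involution fixes the monomials and inverts $t^{1/2}$.

Let $\mathcal{K}_{\alpha,t}$ be the subalgebra of $(\mathcal{Y}_t,*)$ generated by the elements $Y_{\alpha,k}+Y_{\alpha,k}A^{-1}_{\alpha,k+d_\alpha}$ and by the $Y_{\beta,k}^{\pm1}$ with $\beta\neq\alpha$. The quantum Grothendieck ring is $\mathcal{K}_t=\bigcap_\alpha\mathcal{K}_{\alpha,t}$. We recall the following from \cite{Her04, Her05a}, in the conventions of \cite{FHOO22}.

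For each dominant $m$, there is a unique $F_t(m)\in\mathcal{K}_t$ whose only dominant monomial is $m$, with coefficient $1$. Its other monomials are $<m$, and the $F_t(m)$ form a basis of $\mathcal{K}_t$. Write $m=Y_{\alpha_1,k_1}\cdots Y_{\alpha_n,k_n}$ with $k_1\leq\cdots\leq k_n$, and put
\begin{equation*}
E_t(m)=t^\gamma F_t(Y_{\alpha_1,k_1})*\cdots*F_t(Y_{\alpha_n,k_n}),
\end{equation*}
where $\gamma$ is chosen so that $m$ has coefficient $1$. At $t=1$ this is the $q$-character of the standard module, that is, of the corresponding tensor product of fundamental modules. Then $L_t(m)$ is the unique bar-invariant element such that
\begin{equation}\label{eq:KL}
L_t(m)\in E_t(m)+\sum_{m'<m,\ m'\text{ dominant}}t\Z[t]\,E_t(m').
\end{equation}
Hernandez's conjecture states that $L_t(m)|_{t=1}=\chi_q(L(m))$.

\subsection{A criterion for membership in $\mathcal{K}_t$}

For $a\in\Z$, put
\begin{equation*}
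b_a(y)=\prod_{s=0}^{a-1}(1+t^{2s+1-a}y),
\end{equation*}
so that $b_a=1$ for $a\leq0$. Let $\mathcal{U}_j\subset\mathcal{Y}_t$ be the span of the elements $m\,b_{N_j(m)}(A_j^{-1})$, where $m$ runs over all monomials. Note that $N_j(mA_j^{-1})=N_j(m)$. In the language of \cite{BZ05}, membership in $\mathcal{U}_j$ is the quantum Laurent property for the mutation at $j$.

\begin{lemma}\label{2.2}
We have $\mathcal{K}_{\alpha,t}=\bigcap_{k\in\Z}\mathcal{U}_{(\alpha,k)}$. Every maximal monomial of an element of this ring is $\alpha$-dominant.
\end{lemma}

\begin{proof}
Fix $j$, and put $\Pi_{a,b}=\prod_{s=a+1}^b(1+t^{1-2s}A_j^{-1})$, which is $1$ if $b\leq a$. Let $a=N_j(m)$ and $a'=N_j(m')$. By \eqref{eq:compat},
\begin{equation*}
m\,b_a(A_j^{-1})=m*\Pi_{0,a},\qquad\Pi_{0,a}*m'=m'*\Pi_{a',a+a'}.
\end{equation*}
Since $\Pi_{0,a+a'}$ divides $\Pi_{a',a+a'}\Pi_{0,a'}$, the space $\mathcal{U}_j$ is a subalgebra. If $j$ has color $\alpha$, then it contains the generators of $\mathcal{K}_{\alpha,t}$ by \eqref{eq:N}. This proves one inclusion.

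Conversely, let $F\neq0$ lie in the intersection. We first show that $F$ contains an $\alpha$-dominant monomial. Order the sequences $(u_{\alpha,k})_{k\in\Z}$ lexicographically, with smaller $k$ more significant, and let $m$ be a monomial of $F$ whose sequence is largest. Let $Z_k$ be the set of monomials $m'$ of $F$ with $u_{\alpha,l}(m')=u_{\alpha,l}(m)$ for all $l<k$. We claim that $u_{\alpha,k}(m')\geq0$ for all $m'\in Z_k$.

This is clear for $k\ll0$, and we use induction on $k$. Suppose that $m'\in Z_k$ has $u_{\alpha,k}(m')<0$. Put $k'=k-2d_\alpha$ and $j=(\alpha,k-d_\alpha)$. Then $N_j(m')>u_{\alpha,k'}(m')\geq0$. By the choice of $m$, no monomial $m'A_j^s$ with $s>0$ occurs in $F$. Since $F\in\mathcal{U}_j$, some $m'A_j^{-s}$ with $s\geq N_j(m')$ must occur. This monomial lies in $Z_{k'}$ and has $u_{\alpha,k'}<0$, a contradiction. The claim follows, and $m$ is $\alpha$-dominant.

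For every $\alpha$-dominant $m$, a product of generators of $\mathcal{K}_{\alpha,t}$ gives an element $m+\sum_{v\neq0}c_v\,mA^{-v}$, with $v$ supported in color $\alpha$. Subtract multiples of these elements from $F$, starting with the maximal $\alpha$-dominant monomials. By Lemma \ref{2.1}, after finitely many steps we reach an element of the intersection with no $\alpha$-dominant monomial, which must be $0$. Thus $F$ is a combination of these elements, and both assertions follow.
\end{proof}

\section{Simple modules attached to a quiver}\label{Section 3}

In this section and the next, $\Gamma$ denotes any locally finite quiver without loops, with $r_{ij}$ arrows from $i$ to $j$, and $N=(N_j)$ is a finitely supported integer vector. Dimension vectors have finite support, and $\varepsilon_j$ denotes the unit vector at $j$. We put
\begin{equation}\label{eq:Nv}
N[v]_j=N_j+\sum_i(r_{ij}-r_{ji})v_i.
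\end{equation}
For the quiver \eqref{eq:quiver}, we have $N(\psi)[v]=N(\psi A^{-v})$.

\subsection{Raising and lowering operators}

A \emph{kernel} for $(\Gamma,N)$ is a collection of series
\begin{equation*}
\zeta_{ij}(x,y)=u_{ij}(x,y)\,(x-y)^{r_{ij}-\delta_{ij}},\qquad\nu_j(x)=u_j(x)\,x^{-N_j},
\end{equation*}
where the $u_{ij}$ and $u_j$ are invertible formal power series. The \emph{standard kernel} has all $u_{ij}=u_j=1$.

Let $\Lambda_v$ be the ring of power series in a set $\bx$ of variables, $v_j$ of which are attached to the vertex $j$, that are symmetric in the variables at each vertex. We omit the subscripts of $\zeta$ and $\nu$, since they are determined by the vertices of the arguments. For $p\in\C[[x]]$, define $f_j[p]:\Lambda_v\to\Lambda_{v+\varepsilon_j}$ and $e_j[p]:\Lambda_{v+\varepsilon_j}\to\Lambda_v$ by
\begin{align*}
(f_j[p]F)(\bx)&=\sum_{x\in\bx\text{ at }j}p(x)F(\bx\setminus x)\prod_{y\in\bx\setminus x}\zeta(x,y),\\
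(e_j[p]F)(\bx)&=\Res_z\frac{p(z)\nu(z)F(\bx,z)}{\prod_{y\in\bx}\zeta(y,z)}.
\end{align*}
In the first formula, the simple poles along the diagonals cancel by symmetry. In the second, $z$ is a variable at $j$, we expand in $\C((z))[[\bx]]$, and $\Res_z$ is the coefficient of $z^{-1}$.

On $\Lambda_v$ we have
\begin{equation}\label{eq:comm}
[e_i[p],f_j[p']]=\delta_{ij}\Res_zp(z)p'(z)\Phi_j(z),\qquad\Phi_j(z)=\nu(z)\prod_{y\in\bx}\frac{\zeta(z,y)}{\zeta(y,z)}.
\end{equation}
Indeed, consider the sum defining $(f_j[p']F)(\bx,z)$. In the term with $x\in\bx$, the factor $\zeta(x,z)$ cancels the same factor in the denominator of $e_i[p]$, and these terms add up to $f_j[p']e_i[p]F$. The term with $x=z$ is present only for $i=j$, and it gives the right hand side.

Let $\bj=(j_1,\ldots,j_n)$ be a sequence of vertices with $\sum_s\varepsilon_{j_s}=v$, and let $x_s$ be a variable at $j_s$. For $P\in\C[[x_1,\ldots,x_n]]$ and $F\in\Lambda_v$, put
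\begin{equation*}
\sigma_\bj(P)=\Sym\Bigl(P\prod_{s>s'}\zeta(x_s,x_{s'})\Bigr),\qquad
\lambda_\bj(P;F)=\Res_{x_1}\cdots\Res_{x_n}\frac{PF\prod_s\nu(x_s)}{\prod_{s<s'}\zeta(x_s,x_{s'})}.
\end{equation*}
Here $\Sym$ is the sum over the permutations of the variables at each vertex, and we expand in the region $|x_1|\ll\cdots\ll|x_n|$. If $P=\prod_sp_s(x_s)$, then
\begin{equation*}
\sigma_\bj(P)=f_{j_n}[p_n]\cdots f_{j_1}[p_1]\,1,\qquad\lambda_\bj(P;F)=e_{j_1}[p_1]\cdots e_{j_n}[p_n]F.
\end{equation*}
Let $\mathcal{S}_v$ be the span of all $\sigma_\bj(P)$, and let $\mathcal{R}_v$ be the set of $F$ with $\lambda_\bj(P;F)=0$ for all $\bj$ and $P$. We define
\begin{equation*}
L_N(v)=(\mathcal{S}_v+\mathcal{R}_v)/\mathcal{R}_v,\qquad L_N=\bigoplus_vL_N(v).
\end{equation*}

\begin{lemma}\label{3.1}
The space $L_N(v)$ is a finite-dimensional $\Lambda_v$-module that does not depend on the kernel, and it is zero for all but finitely many $v$ of a given total dimension. For any kernel, the operators $e_j[p]$ and $f_j[p]$ act on $L_N$. The $f$'s generate $L_N$ from $1$, and every nonzero element of $L_N(v)$ is sent to a nonzero multiple of $1$ by a product of $e$'s.
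\end{lemma}

\begin{proof}
Invertible series and elements of $\Lambda_v$ can be absorbed into $P$. Hence $\mathcal{S}_v$ and $\mathcal{R}_v$ are ideals that do not depend on the kernel. For the standard kernel, $\lambda_\bj(P;F)$ vanishes when $PF$ has large order. So $\mathcal{R}_v$ has finite codimension, and only products $P=\prod_sp_s(x_s)$ matter in the definitions. Also $\lambda_\bj=0$ unless each $j_s$ has $N_{j_s}>0$ or receives an arrow from an earlier vertex of $\bj$. This gives the finiteness in $v$.

The $f$'s preserve $\bigoplus\mathcal{S}_v$, and the $e$'s preserve $\bigoplus\mathcal{R}_v$. By \eqref{eq:comm} and induction on the total dimension, the $f$'s also preserve $\bigoplus\mathcal{R}_v$, and then the $e$'s preserve $\bigoplus(\mathcal{S}_v+\mathcal{R}_v)$. The last assertion is now the definition of $L_N$.
\end{proof}

\subsection{Identification with $L(\psi)$}

\begin{proposition}\label{3.2}
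Let $\Gamma$ be the quiver \eqref{eq:quiver} and let $N=N(\psi)$. Then $L(\psi)\cong L_N$, and $\psi A^{-v}$ is the only generalized eigenvalue of the $\phi^\pm_\alpha(z)$ on $L_N(v)$.
\end{proposition}

\begin{proof}
For $i=(\alpha,c)$ and $j=(\beta,c')$, put $s_{ij}(x,y)=S_{\alpha\beta}(ce^x,c'e^y)$. These series satisfy
\begin{equation}\label{eq:s}
s_{ij}(x,y)=(\text{unit})\cdot(x-y)^{r_{ij}-r_{ji}},\qquad s_{ij}(x,y)s_{ji}(y,x)=1,\qquad s_{jj}(0,0)=-1.
\end{equation}
Consequently there is a kernel with $\zeta_{ij}(x,y)/\zeta_{ji}(y,x)=s_{ij}(x,y)$. For $i\neq j$, set one of $u_{ij},u_{ji}$ equal to $1$ and solve for the other. For $i=j$, take $u_{jj}=(-s_{jj})^{1/2}$ with constant term $1$. We also take $\nu_{(\alpha,c)}(x)=\psi_\alpha(ce^x)$.

If $y\in\bx$ is a variable at $(\beta,c')$, write $S_\alpha(z;y)=S_{\alpha\beta}(z,c'e^y)$. Let $\phi^\pm_\alpha(z)$ act on $L_N(v)$ by the two expansions of
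\begin{equation*}
\phi_\alpha(z)=\psi_\alpha(z)\prod_{y\in\bx}S_\alpha(z;y).
\end{equation*}
The maximal ideal of $\Lambda_v$ acts nilpotently. So $\phi_\alpha(z)$ is an operator-valued rational function, whose only eigenvalue is the $\alpha$-th component of $\psi A^{-v}$. Next, put
\begin{equation*}
x^-_{\alpha,n}=\sum_{c\in\C^*}f_{(\alpha,c)}[c^ne^{nx}],\qquad x^+_{\alpha,n}=\kappa_\alpha\sum_{c\in\C^*}e_{(\alpha,c)}[c^ne^{nx}].
\end{equation*}
These sums are finite on each $L_N(v)$ by Lemma \ref{3.1}. The relations \eqref{eq:R1} hold because $f_j$ adds one variable and $e_j$ removes one. Since $\Phi_{(\alpha,c)}(x)=\phi_\alpha(ce^x)$, equation \eqref{eq:comm} gives
\begin{equation*}
[x^+_{\alpha,n},x^-_{\beta,n'}]=\delta_{\alpha\beta}\,\kappa_\alpha\sum_{c\in\C^*}\Res_{z=c}z^{n+n'}\phi_\alpha(z)\frac{dz}{z}.
\end{equation*}
By the residue theorem, this is \eqref{eq:R2}.

On a given $L_N(v)$, the operators $e_j[p]$ and $f_j[p]$ depend only on a finite jet of $p$, and they vanish for almost all $j$. By polynomial interpolation, each of them agrees on $L_N(v)$ with a linear combination of the $x^\pm_{\alpha,n}$. Lemma \ref{3.1} then shows that $L_N$ is a graded simple highest weight module of highest $\ell$-weight $\psi$. Hence it is $L(\psi)$.
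\end{proof}

\subsection{The grading and a divisibility property}

We now use the standard kernel, for which $\mathcal{S}_v$ and $\mathcal{R}_v$ are homogeneous. We give a polynomial of degree $\delta$ in $L_N(v)$ the degree
\begin{equation}\label{eq:deg}
2\delta-\sum_jN_jv_j-\sum_{i,j}r_{ij}v_iv_j+\sum_jv_j^2.
\end{equation}
Let $G_N(v)\in\N[t^{\pm1}]$ be the graded dimension of $L_N(v)$. Proposition \ref{4.1} will show that this agrees with \eqref{eq:G}. Note that $G_N(0)=1$, and that $G_N(v)$ depends only on the restrictions of $\Gamma$ and $N$ to the support of $v$.

\begin{lemma}\label{3.3}
Let $v_j=0$ and $a=N[v]_j$. Then $\sum_{n\geq0}G_N(v+n\varepsilon_j)y^n$ is $b_a(y)$ times a series with coefficients in $\N[t^{\pm1}]$.
\end{lemma}

\begin{proof}
We may assume that $a>0$. Let $H=\bigoplus_nL_N(v+n\varepsilon_j)$. The ring $R$ of symmetric polynomials in the variables at the other vertices acts on $H$, and commutes with $e_j[p]$ and $f_j[p]$. For $0\leq s<a$, let $f_s=f_j[x^s]$, and let $e_s$ be $(-1)^ne_j[x^s]$ on the $(n+1)$-st summand. By \eqref{eq:deg}, both have degree $2s+1-a$.

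Since $\zeta_{jj}(x,y)=(x-y)^{-1}$ is antisymmetric, the $f_s$ anticommute with each other, and so do the $e_s$. On the $n$-th summand,
\begin{equation*}
\Phi_j(z)=\pm(-1)^nz^{-a}(1+O(z^{-1})),
\end{equation*}
where the sign $\pm$ and the series in parentheses are independent of $n$, and the series has coefficients in $R$. By \eqref{eq:comm}, the anticommutator $e_sf_{s'}+f_{s'}e_s$ is therefore a homogeneous element of $R$. It is $0$ for $s+s'<a-1$, and $\pm1$ for $s+s'=a-1$. The matrix of anticommutators is thus invertible over $R$. After replacing the $e_s$ by homogeneous $R$-linear combinations, we may assume that it is the identity.

Then $H$ is a module over the Clifford algebra on $2a$ generators. Hence it is the tensor product of the exterior algebra on $f_0,\ldots,f_{a-1}$ with the common kernel of the $e_s$. The exterior algebra has bigraded dimension $b_a(y)$.
\end{proof}

\section{Framed quiver moduli and intersection forms}\label{Section 4}

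\subsection{The skyscraper multiplicity}

A \emph{framing} for $N$ is a pair $w^\pm$ of dimension vectors with $w^+-w^-=N$. We add a vertex $\infty$, with $w^+_j$ arrows $\infty\to j$ and $w^-_j$ arrows $j\to\infty$. We allow both kinds of arrows at the same vertex.

Let $\Rep(v)$ be the space of representations of dimension $v$ on $\Gamma$ and $1$ at $\infty$, and let $GL_v=\prod_jGL_{v_j}$. A representation is \emph{cyclic} if it is generated by the line at $\infty$. This is the stability condition given by the determinant character of $GL_v$. The group acts freely on the cyclic locus, with smooth quotient $X(v)$, and the map $\pi:X(v)\to M(v)=\Rep(v)/\!\!/GL_v$ is projective \cite{King94, ER09}. If $X(v)$ is not empty, then
\begin{equation}\label{eq:dim}
\dim X(v)=\sum_j(w_j^++w_j^-)v_j+\sum_{i,j}r_{ij}v_iv_j-\sum_jv_j^2.
\end{equation}
We identify the variables at $j$ with the Chern roots of the tautological bundle $V_j$ on $X(v)$. The vertex simple representations are denoted by $S_j$ and $S_\infty$.

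For a constructible complex $K$ on a variety with a base point $i_0$, put
\begin{equation*}
\sk(K)=\sum_nt^{-n}\operatorname{rank}\bigl(H^n(i_0^!K)\to H^n(i_0^*K)\bigr).
\end{equation*}
This is additive, and it is multiplicative under external products. We have $\sk(\C_0[n])=t^n$. For any other simple perverse sheaf $\sk$ vanishes, since $i_0^!$ lives in positive degrees and $i_0^*$ in negative degrees. So for a direct sum of shifted simple perverse sheaves, $\sk$ is the graded multiplicity of $\C_0$. By the decomposition theorem \cite{BBD}, this applies to
\begin{equation*}
K(v)=\pi_*\C_{X(v)}[\dim X(v)].
\end{equation*}

\begin{proposition}\label{4.1}
For every framing for $N$, we have $\sk(K(v))=G_N(v)$. Moreover, the image of $H^*(i_0^!K(v))$ in $H^*(i_0^*K(v))$ consists of polynomials in the Chern classes of the $V_j$.
\end{proposition}

\begin{proof}
Write $X=X(v)$ and $Z=\pi^{-1}(0)$. Scaling all arrows contracts $M(v)$ to $0$, so $H^*(X)\cong H^*(Z)$. The map that defines $\sk(K(v))$ is therefore the natural map
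\begin{equation}\label{eq:int}
H_*(Z)\longrightarrow H_*^{BM}(X)\cong H^*(X).
\end{equation}

For a sequence $\bj$ as in Section \ref{Section 3}, let $Y_\bj$ parametrize the chains of cyclic representations $V^n\twoheadrightarrow\cdots\twoheadrightarrow V^0=S_\infty$ in which the $s$-th kernel is $S_{j_s}$. A cyclic representation lies in $Z$ exactly when all its composition factors are vertex simples. So the maps $Y_\bj\to Z$, given by $V^n$, are jointly surjective.

Let $V'$ be cyclic. An extension of $V'$ by $S_j$ is cyclic if and only if it does not split. Also $\operatorname{Hom}(V',S_j)=0$, so there is an exact sequence
\begin{equation*}
0\longrightarrow(V'_j)^*\longrightarrow\C^{w^+_j}\oplus\bigoplus_{i\to j}(V'_i)^*\longrightarrow\Ext^1(V',S_j)\longrightarrow0.
\end{equation*}
Hence $Y_\bj$ is a tower of projective bundles $\mathbb{P}(\Ext^1(V^{s-1},S_{j_s}))$. It is smooth and projective, and its cohomology is generated by the first Chern classes $x_1,\ldots,x_n$ of the kernels. By the exact sequence, the pushforward along the $s$-th bundle is
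\begin{equation*}
F\longmapsto\pm\Res_{x_s}\frac{F}{x_s^{w^+_{j_s}}\prod_{s'<s}\zeta(x_{s'},x_s)}.
\end{equation*}
Let $E=\prod_sx_s^{w^-_{j_s}}\in\Lambda_v$, and let $\rho:\Lambda_v\to H^*(X)$ send $F$ to the class of $EF$. Iterating the last formula gives
\begin{equation}\label{eq:lambda}
\lambda_\bj(P;F)=\pm\int_{Y_\bj}P\cdot\rho(F).
\end{equation}

On the other hand, $Y_\bj$ lies in the bundle of complete flags in the $V_j$ over $X$. It is the zero locus of the components of the arrows from the $s$-th line to the $s'$-th line for $s>s'$, together with the arrows to $\infty$. These are independent linear conditions on $\Rep(v)$, so they form a regular section. Multiplying by its Euler class and pushing forward along the flag bundle, we get
\begin{equation}\label{eq:sigma}
(Y_\bj\to X)_*(P)=\pm\rho(\sigma_\bj(P)).
\end{equation}

The mixed Hodge structure on $H^n(X)\cong H^n(Z)$ is pure of weight $n$, because $X$ is smooth and $Z$ is projective. The kernel of $H^n(Z)\to\bigoplus_\bj H^n(Y_\bj)$ is the part of weight less than $n$ \cite[8.2.5]{Del74}, so this map is injective. By \eqref{eq:lambda} and Poincar\'e duality on the $Y_\bj$, it follows that $\ker\rho=\mathcal{R}_v$. Dually, $\bigoplus_\bj H_*(Y_\bj)\to H_*(Z)$ is surjective. By \eqref{eq:sigma}, the image of \eqref{eq:int} is $\rho(\mathcal{S}_v)$.

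Thus $\rho$ identifies $L_N(v)$ with the image of \eqref{eq:int}, which proves the second assertion. By \eqref{eq:dim}, the degree \eqref{eq:deg} is the cohomological degree of $\rho(F)$ minus $\dim X$. Finally, $\sk(K(v))$ is invariant under $t\mapsto t^{-1}$, since $K(v)$ is Verdier self-dual. This proves the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.1}]
Combine Propositions \ref{3.2} and \ref{4.1}.
\end{proof}

\begin{example}\label{4.2}
Let $\g$ be of type $G_2$, with $\alpha$ short and $\beta$ long, and let $m=Y_{\alpha,0}$. There is an arrow from $\infty$ to $(\alpha,1)$, and $\Gamma$ contains the path
\begin{equation*}
(\alpha,1)\to(\beta,4)\to(\alpha,7)\to(\alpha,5)\to(\beta,8)\to(\alpha,11).
\end{equation*}
For each of its seven initial segments, including the empty one, $X(v)$ is a point. These give the seven monomials of $\chi_q(L(m))$. If we add $(\alpha,3)$ to the first four vertices, we close an oriented cycle. Then $X(v)=M(v)=\mathbb{A}^1$, and $G_N(v)=0$.

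In type $D_4$, let $\alpha$ be the trivalent node and $m=Y_{\alpha,0}$. Let $v$ be $1$ at $(\alpha,1)$, at $(\alpha,3)$ and at the three vertices $(\beta,2)$ with $\beta\neq\alpha$. Then $\pi$ is the blow-up of $\mathbb{A}^3$ at the origin, and $G_N(v)=t+t^{-1}$. This is the two-dimensional $\ell$-weight space of the $29$-dimensional fundamental module.
\end{example}

\subsection{Adding a framing arrow}

The following triangularity property is the main step in the proof of Theorem \ref{1.2}.

\begin{theorem}\label{4.3}
Fix a vertex $j$, and let $N'=N-\varepsilon_j$. There are polynomials $c_{v'}(t)$, with $c_0=1$ and $c_{v'}\in t\N[t]$ for $v'\neq0$, such that for all $v$
\begin{equation}\label{eq:tri}
t^{v_j}G_N(v)=\sum_{0\leq v'\leq v}c_{v'}(t)\,G_{N'[v']}(v-v').
\end{equation}
\end{theorem}

\begin{proof}
Choose a framing for $N$. Adding one arrow $j\to\infty$ gives a framing for $N'$, and we mark the corresponding objects with a prime. Let $\iota:M(v)\to M'(v)$ be the closed embedding given by setting the new arrow to zero. We will compute $\sk(\iota^*K'(v))$ in two ways.

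\emph{Step 1.} The new arrow does not affect cyclicity, so $X'(v)$ is a vector bundle of rank $v_j$ over $X(v)$. Scaling the new arrow contracts $M'(v)$ onto its fixed locus $\iota(M(v))$, and the limit map $p:M'(v)\to M(v)$ forgets this arrow. The contraction lemma \cite{Spr84} gives $\iota^*K'(v)\cong p_*K'(v)\cong K(v)[v_j]$. By Proposition \ref{4.1},
\begin{equation*}
\sk(\iota^*K'(v))=t^{v_j}G_N(v).
\end{equation*}

\emph{Step 2.} We recall the stratification of $M'(v)$ by representation type \cite{LP90}. A semisimple representation has a unique simple summand $S$ that is nonzero at $\infty$. Let $U(v')\subset M'(v')$ be the open set of simple representations. It is smooth, and it is irreducible and dense if it is not empty. Let $M^\circ(v-v')$ be the moduli space of semisimple representations of $\Gamma$ itself. The direct sum map
\begin{equation*}
\mu:M'(v')\times M^\circ(v-v')\longrightarrow M'(v)
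\end{equation*}
is finite, since it is equivariant for the scaling of all arrows and $\mu^{-1}(0)=\{0\}$. Every stratum of $M'(v)$ is the homeomorphic image of a product $U(v')\times T$, where $T$ is a stratum of $M^\circ(v-v')$, and this product is its full preimage under $\mu$. The only zero-dimensional $T$ is $\{0\}$, because the strata are stable under scaling.

By Luna's slice theorem, near the class of a semisimple representation the map $\pi'$ is \'etale locally the corresponding map for the $\Ext$-quiver of its simple summands \cite{LP90, ER09}. In particular, $K'(v)$ is constructible for this stratification. An irreducible local system on $U(v')\times T$ is an external product. Hence, up to shift, each simple summand of $K'(v)$ has the form
\begin{equation*}
\mathcal{P}=\mu_*\bigl(\IC(M'(v'),\mathcal{L}_1)\boxtimes\IC(\overline{T},\mathcal{L}_2)\bigr).
\end{equation*}
The preimage of $\iota(M(v))$ under $\mu$ is $\iota(M(v'))\times M^\circ(v-v')$, since $\mu$ is finite and equivariant for the scaling of the new arrow. Proper base change gives
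\begin{equation*}
\sk(\iota^*\mathcal{P})=\sk\bigl(\iota^*\IC(M'(v'),\mathcal{L}_1)\bigr)\cdot\sk\bigl(\IC(\overline{T},\mathcal{L}_2)\bigr).
\end{equation*}
The second factor vanishes unless $T=\{0\}$.

\emph{Step 3.} We determine the summands with $T=\{0\}$. Take a point $\xi=S\oplus\bigoplus_iS_i^{v_i-v'_i}$ with $S\in U(v')$. Its stabilizer is $GL_{v-v'}$. The Luna slice at $\xi$ is the product of the vector space $\Ext^1(S,S)$ with the space of framed representations of $\Gamma$ of dimension $v-v'$, for the framing
\begin{equation*}
\widetilde{w}^+_i=\dim\Ext^1(S,S_i),\qquad\widetilde{w}^-_i=\dim\Ext^1(S_i,S).
\end{equation*}
The determinant character restricts to the determinant character, so the stability condition is again cyclicity. There are no homomorphisms between $S$ and $S_i$, and the Euler form gives $\widetilde{w}^+-\widetilde{w}^-=N'[v']$. By Proposition \ref{4.1}, the summands of $K'(v)$ attached to the stratum $U(v')\times\{0\}$ are given by a graded local system whose graded rank is $G_{N'[v']}(v-v')$.

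This local system is trivial. Indeed, let $h$ be the inclusion of the stratum. The local system is the image of the cohomology sheaves of $h^!K'(v)$ in those of $h^*K'(v)$. By the second part of Proposition \ref{4.1}, its fiber at $\xi$ consists of polynomials in the Chern classes of the tautological bundles of the slice. On $\pi'^{-1}(\xi)$, these bundles differ from the global bundles $V_i$ by trivial summands. So the fiber consists of restrictions of cohomology classes of $X'(v)$, and these are invariant under monodromy.

\emph{Step 4.} Put $c_{v'}=\sk(\iota^*\IC(M'(v')))$ if $U(v')\neq\varnothing$, and $c_{v'}=0$ otherwise. This does not depend on $v$, and Steps 1--3 give \eqref{eq:tri}. The space $M'(0)$ is a point, so $c_0=1$. If $v'\neq0$ and $U(v')\neq\varnothing$, then $M'(v')$ has positive dimension. The stalk of its intersection complex at $0$ then lies in strictly negative degrees, so $c_{v'}\in t\N[t]$.
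\end{proof}

\section{The Kazhdan-Lusztig algorithm and its applications}\label{Section 5}

\subsection{Proof of Theorem \ref{1.2}}

Let $C$ be of finite type. For a dominant monomial $m$, put
\begin{equation*}
\chi_t(m)=\sum_vG_{N(m)}(v)\,mA^{-v}.
\end{equation*}
Only vertices in $I\times q^\Z$ contribute, since these form a union of connected components of $\Gamma$. The coefficients are nonnegative, and $\chi_t(m)|_{t=1}=\chi_q(L(m))$ by Theorem \ref{1.1}. So the sum is finite. It is bar-invariant by Proposition \ref{4.1} and Verdier duality. It lies in every $\mathcal{U}_j$ by Lemma \ref{3.3}, and hence in $\mathcal{K}_t$ by Lemma \ref{2.2}.

It follows that $\chi_t(m)-F_t(m)$ is a combination of the $F_t(m')$ with $m'<m$. Thus the $\chi_t(m)$ form a basis of $\mathcal{K}_t$. By Lemma \ref{2.1}, no dominant monomial is smaller than $Y_{\alpha,k}$, so $\chi_t(Y_{\alpha,k})=F_t(Y_{\alpha,k})$.

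\begin{lemma}\label{5.1}
Let $Y=Y_{\alpha,k}$, and let $m$ be a dominant monomial in the variables $Y_{\beta,l}$ with $l\leq k$. Then
\begin{equation*}
t^{-\cN(m,Y)/2}\chi_t(m)*\chi_t(Y)\in\chi_t(mY)+\sum_{m'<mY}t\N[t]\,\chi_t(m'),
\end{equation*}
where the sum is over dominant monomials.
\end{lemma}

\begin{proof}
The left hand side lies in $\mathcal{K}_t$, and all its monomials are $\leq mY$. So it equals $\sum_{v'}a_{v'}\chi_t(mYA^{-v'})$, where $a_{v'}=0$ unless $mYA^{-v'}$ is dominant. By Lemma \ref{2.1}, all such $v'$ are supported on
\begin{equation*}
J_k=\{(\beta,l)\mid l+d_\beta\leq k\}.
\end{equation*}
We compare the coefficients of $mYA^{-v}$ for $v$ supported on $J_k$.

Put $j=(\alpha,k-d_\alpha)$. By \eqref{eq:N}, the restriction of $N(Y)$ to $J_k$ is $-\varepsilon_j$. No arrow leads from $\infty$ into $J_k$, so $G_{N(Y)}(v)=0$ for every nonzero $v$ supported on $J_k$. Hence only the term $Y$ of $\chi_t(Y)$ contributes. By \eqref{eq:compat}, we have $\cN(A^{-v},Y)=2v_j$. We obtain
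\begin{equation*}
t^{v_j}G_{N(m)}(v)=\sum_{0\leq v'\leq v}a_{v'}\,G_{N(mY)[v']}(v-v')
\end{equation*}
for all $v$ supported on $J_k$. Since $G_N(0)=1$, these equations determine the $a_{v'}$ recursively. Theorem \ref{4.3}, applied to the full subquiver on $J_k$, shows that the $c_{v'}$ satisfy the same equations. Thus $a_{v'}=c_{v'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.2}]
We show, by induction on the number of factors of $m$, that
\begin{equation}\label{eq:E}
E_t(m)=\chi_t(m)+\sum_{m'<m}P_{m,m'}(t)\chi_t(m'),\qquad P_{m,m'}\in t\N[t].
\end{equation}
This is trivial for $m=1$. Assume it for $m$, and let $Y$, $k$ and $j$ be as in Lemma \ref{5.1} and its proof. By definition,
\begin{equation*}
E_t(mY)=t^{-\cN(m,Y)/2}E_t(m)*\chi_t(Y).
\end{equation*}
Let $m'=mA^{-v}$ occur in \eqref{eq:E}. By Lemma \ref{2.1}, the vector $v$ is supported on $J_k$, and $m'$ involves only variables of index at most $k$. So Lemma \ref{5.1} applies to $m'$. Also $\cN(m',Y)-\cN(m,Y)=2v_j\geq0$. This proves \eqref{eq:E} for $mY$.

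Inverting the unitriangular system \eqref{eq:E} shows that $\chi_t(m)$ satisfies \eqref{eq:KL}. As it is bar-invariant, it equals $L_t(m)$. Setting $t=1$ in \eqref{eq:E} gives the statement on multiplicities.
\end{proof}

By the relative hard Lefschetz theorem \cite{BBD}, each coefficient of $L_t(m)$ is the character of a finite-dimensional $\mathfrak{sl}_2$-module. In particular, it is symmetric and unimodal.

\subsection{Shifted algebras and quantum affinizations}

The algorithm also computes the characters of the infinite-dimensional simple modules.

\begin{corollary}\label{5.2}
Let $C$ be of finite type, let $\psi$ be any $\ell$-weight, and let $v$ be supported on $I\times q^\Z$. There is a dominant monomial $m$ such that $N(m)$ and $N(\psi)$ agree on the support of $v$. For any such $m$, the multiplicity of $\psi A^{-v}$ in $L(\psi)$ is the coefficient of $mA^{-v}$ in $L_t(m)|_{t=1}$.
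\end{corollary}

\begin{proof}
Solve \eqref{eq:N} for the exponents $u_{\alpha,k}$ on a large finite interval of indices $k$. Add a large constant to make them nonnegative, and set the remaining exponents to zero. This gives $m$. Since $G_N(v)$ depends only on the restriction of $N$ to the support of $v$, the claim follows from Theorems \ref{1.1} and \ref{1.2}.
\end{proof}

For a general $v$, the spaces $X(v)$ and $M(v)$ are products over the cosets of $q^\Z$, so the multiplicity is a product of such coefficients.

Next, let $C$ be symmetrizable with $C_{\alpha\beta}C_{\beta\alpha}\leq3$ for $\alpha\neq\beta$. Then $-B_{\alpha\beta}<d_\alpha+d_\beta$, and this is all that \eqref{eq:A} requires. Since the $A_j$ are independent, we can choose a $\mathbb{Q}$-valued skew-symmetric form $\cN$ satisfying \eqref{eq:compat}. We adjoin the rational powers of $t$ to $\mathcal{Y}_t$.

Consider the finite sums of series $\sum_vc_v\,mA^{-v}$ with the following property: for each color $\alpha$, only finitely many $v$ with $c_v\neq0$ have a given total dimension outside the color $\alpha$. They form a ring under $*$. An \emph{$\alpha$-slice} of such an element is the sum of its terms in one coset of the group generated by the $A_{\alpha,k}$, and it is a finite sum. Let $\mathcal{K}_t$ be the subring of elements whose $\alpha$-slices lie in $\mathcal{K}_{\alpha,t}$ for every $\alpha$.

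\begin{theorem}\label{5.3}
In this setting, the elements $F_t(m)$, $E_t(m)$ and $L_t(m)$ exist and are characterized as in Section \ref{Section 2.2}. For every dominant $m$, we have $L_t(m)=\sum_vG_{N(m)}(v)\,mA^{-v}$. In particular, $L_t(m)|_{t=1}=\chi_q(L(m))$.
\end{theorem}

\begin{proof}
The proofs of Lemmas \ref{2.1} and \ref{2.2} use only \eqref{eq:A}, \eqref{eq:N} and \eqref{eq:compat}. For dominant $m$, the module $L(m)$ is integrable with finite-dimensional weight spaces \cite{Her05b}. So $\chi_t(m)$ has the required finiteness property. Lemmas \ref{3.3} and \ref{2.2}, applied to each slice, show that $\chi_t(m)\in\mathcal{K}_t$.

By Lemma \ref{2.2}, every maximal monomial of an element of $\mathcal{K}_t$ is dominant. Hence such an element is determined by its dominant terms. By Lemma \ref{2.1}, the $\chi_t(m)$ form a basis of $\mathcal{K}_t$, and $F_t(m)$ exists as a unitriangular combination of them. The proofs of Lemma \ref{5.1} and of \eqref{eq:E} now apply without change. They show that $\chi_t(m)$ is bar-invariant and satisfies \eqref{eq:KL}. Such an element is unique, because by \eqref{eq:E} the difference of two of them is a bar-invariant combination of the $\chi_t(m')$ with coefficients in $t\Z[t]$.
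\end{proof}

\subsection{Twisted algebras}

Let $\g$, $\sigma$, $r$ and $\omega$ be as in Theorem \ref{1.3}. In the Drinfeld presentation of the twisted algebra (see \cite{Her10, Dam15}), the generators are indexed by $\alpha\in I$ and satisfy
\begin{equation*}
x^\pm_{\sigma\alpha,n}=\omega^nx^\pm_{\alpha,n},\qquad\phi^\pm_{\sigma\alpha}(z)=\phi^\pm_\alpha(\omega^{-1}z).
\end{equation*}
The relations \eqref{eq:R1} hold with $S_{\alpha\beta}$ replaced by $S^\sigma_{\alpha\beta}(z,y)=\prod_{k=0}^{r-1}S_{\sigma^k\alpha,\beta}(\omega^kz,y)$. The relation \eqref{eq:R2} becomes
\begin{equation}\label{eq:R2tw}
[x^+_{\alpha,n},x^-_{\beta,n'}]=\kappa_\alpha\sum_{s=0}^{r-1}\delta_{\sigma^s\alpha,\beta}\,\omega^{sn'}(\phi^+_{\alpha,n+n'}-\phi^-_{\alpha,n+n'}),
\end{equation}
for nonzero constants $\kappa_\alpha$ that depend only on the orbit of $\alpha$. As before, these relations characterize the simple highest weight modules, which are now graded by the orbits of colors.

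\begin{proof}[Proof of Theorem \ref{1.3}]
We use the \emph{untwisted} quiver \eqref{eq:quiver} on $I\times q^\Z$, with $N=N(\psi)$, and we change only the kernel. For $i=(\alpha,c)$ and $j=(\beta,c')$, put
\begin{equation*}
s_{ij}(x,y)=S^\sigma_{\alpha\beta}(ce^x,c'e^y),\qquad\nu_i(x)=\psi^\sigma_\alpha(ce^x).
\end{equation*}
The factors with $k\neq0$ are invertible series, since $\omega^k\notin q^\Z$. The identity $s_{ij}(x,y)s_{ji}(y,x)=1$ follows by pairing the factor $k$ of one product with the factor $-k$ of the other. In $s_{jj}(0,0)$, the factors $k$ and $-k$ cancel in the same way, and a factor with $\omega^k=-1$ equals $1$. So \eqref{eq:s} holds, and we obtain a kernel as in Proposition \ref{3.2}.

Define $\phi_\alpha(z)$ on $L_N(v)$ as in that proof, using $\psi^\sigma$ and $S^\sigma$. Its only eigenvalue is the $\alpha$-th component of $(\psi A^{-v})^\sigma$. Put
\begin{equation*}
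x^-_{\alpha,n}=\sum_{k=0}^{r-1}\sum_{c\in q^\Z}\omega^{-kn}f_{(\sigma^k\alpha,c)}[c^ne^{nx}],
\end{equation*}
and define $x^+_{\alpha,n}$ by the same formula, with $\kappa_\alpha e$ in place of $f$. The symmetry conditions are clear. The twisted relations \eqref{eq:R1} follow from $S^\sigma_{\alpha,\sigma\beta}(z,y)=S^\sigma_{\alpha\beta}(z,\omega^{-1}y)$. By \eqref{eq:comm},
\begin{equation*}
[x^+_{\alpha,n},x^-_{\beta,n'}]=\kappa_\alpha\sum_s\delta_{\sigma^s\alpha,\beta}\,\omega^{sn'}\sum_{k,c}\Res_{z=\omega^{-k}c}z^{n+n'}\phi_\alpha(z)\frac{dz}{z}.
\end{equation*}
The points $\omega^{-k}c$ are distinct, and they include all the poles of $\phi_\alpha$ in $\C^*$. This gives \eqref{eq:R2tw}. Interpolation at these points recovers each $e_j[p]$ and $f_j[p]$, so $L_N$ is simple by Lemma \ref{3.1}. Thus $L_N\cong L^\sigma(\psi^\sigma)$. The spaces $L_N(v)$ do not depend on the kernel, and the theorem follows from Proposition \ref{3.2}.
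\end{proof}

\section{Conclusion}\label{Section 6}

We have shown that the character of a simple module depends only on the quiver $\Gamma$ and on the orders of the zeros and poles of its highest $\ell$-weight, and that it is computed by the decomposition theorem for framed quiver moduli. Two properties of the resulting polynomials, namely the divisibility in Lemma \ref{3.3} and the triangularity in Theorem \ref{4.3}, identify them with the output of Hernandez's algorithm. Neither property uses any assumption on the root lengths.

Two questions remain. Theorem \ref{1.1} holds for every symmetrizable Cartan matrix, but our proof of the algorithm needs \eqref{eq:A}, which fails for instance in type $A_1^{(1)}$. A different standard basis seems to be needed there. It would also be interesting to relate the grading \eqref{eq:deg}, for tensor products of KR-modules, to the grading of the fermionic sums in \cite{HKOTY99, DFK14, Lin19}.

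\end{document}
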